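# Determinant classes are motivated: a product formula for Nori motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a product formula for the determinant of the cohomology of an arbitrary Nori motivic sheaf on a complex variety, as an isomorphism of motives. It follows that, for every smooth projective variety, the Hodge class spanning the top exterior power of the middle cohomology is motivated, hence absolute Hodge. We also show that the generalized Weil classes considered by Fresán are absolute Hodge. Finally, we prove Deligne's conjecture on rank one motives, in the category of absolute Hodge motives, for equivariant determinants of cohomology.

## 1. Introduction

### 1.1. The problem

Let $X$ be a smooth projective complex variety of dimension $n$, and put $b=b_n(X)$. The line
$$\textstyle\bigwedge^b H^n(X,\mathbb Q)\subset H^{nb}(X^b,\mathbb Q)$$
is a Hodge structure of rank one, so it is spanned by a Hodge class. We call this the *determinant class*. The Hodge conjecture predicts that it is motivated in André's sense [An], and hence absolute Hodge in Deligne's sense [D3], which involves the de Rham and all étale components simultaneously.

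For odd $n$ the class is a power of a symplectic form, and there is nothing to prove. For even $n$, duality shows only that its tensor square is motivated. The motivic Galois group of $\mathbb C$ is not known to be connected, and it could act on the class through a character of order two.

An automorphism of order $d$ gives further classes, in determinants taken over $\mathbb Q(\zeta_d)$. These generalize the Weil classes of abelian varieties. Fresán [Fr, §2.3] considers them for actions without fixed points whose relevant cohomology lies in the middle degree. He writes: "It is not known whether they are absolute Hodge".

Both questions are instances of Deligne's conjecture that motives of rank one come from algebraic Hecke characters [D2, Conj. 8.1(iii)]. See also Kahn's conjecture on determinants of pure motives [Ka, Conj. 2].

### 1.2. Previous results

The *realizations* of the determinant of cohomology are understood. T. Saito [Sa] computed the $\ell$-adic realization, and Saito and Terasoma [ST] computed the periods. Their "motivic formula" [ST, Thm. 3] combines these two computations and gives evidence for Deligne's conjecture. It does not produce a motivated correspondence.

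Maillot and Rössler [MR] and Fresán [Fr] proved versions of the Gross–Deligne period conjecture for equivariant determinants. Further examples appear in the appendix of Kahn–Otsubo [KO].

The *classes* are known to be motivated when the relevant motive is of abelian type, or deforms to one that is [An, Thms. 0.5 and 0.6.2]. This covers the determinant classes of hypersurfaces and K3 surfaces. For K3 surfaces their algebraicity was studied by Varesco [Va], and it follows from the result announced in [OAI]. These methods do not apply to an arbitrary surface, which may be rigid.

### 1.3. New results

A *Fermat motive* is an object of the Tannakian category generated by the cohomology of Fermat hypersurfaces. A motive with coefficients in a number field $E$ is called Fermat if its underlying rational motive is. Ranks and determinants are taken over $E$, and the determinant of a complex is the alternating one.

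**Theorem A (product formula).** *Let $X$ be a quasi-projective complex variety, and $K$ a bounded complex of Nori motivic sheaves on $X$ with coefficients in $E$. Let $X=\bigsqcup X_\alpha$ be a finite partition into smooth connected locally closed subvarieties on which $K$ is lisse, and choose points $x_\alpha\in X_\alpha$. Then there is a Fermat motive $F$ of rank one and an isomorphism of motives*
$$\det R\Gamma_c(X,K)\;\cong\;F\otimes\bigotimes_\alpha(\det K_{x_\alpha})^{\otimes\chi(X_\alpha)}.$$

Since $F$ is of abelian type, it is determined by its Hodge realization.

**Theorem B.** *For every smooth projective complex variety $X$ of dimension $n$, with $b=b_n(X)$, there is an isomorphism of André motives*
$$\textstyle\bigwedge^b h^n(X)\cong\mathbb Q(-nb/2).$$
*In particular, the determinant class is motivated and absolute Hodge.*

Let $\tau$ be an automorphism of $X$ of order $d$, and put $E=\mathbb Q(\zeta_d)$. Let $h^j(X,\tau)$ be the part of $h^j(X)$ on which $\tau$ acts through primitive $d$-th roots of unity. It is a motive with coefficients in $E$.

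**Theorem C.** *Suppose that $\det_E h^j(X,\tau)$ is of abelian type for all $j<n$. Then $\det_E h^n(X,\tau)$ is of abelian type, and all its Hodge classes are motivated and absolute Hodge.*

The hypothesis holds when $h^j(X,\tau)=0$ for $j<n$, so this answers Fresán's question. It also holds for every surface, and for smooth complete intersections of ample divisors in flag varieties or abelian varieties.

**Theorem D.** *Let $X$ be smooth and projective of dimension $n$ over a field $k\subset\mathbb C$.*

1. *The motive $\det h^n(X)(nb/2)$ is an Artin motive.*
2. *Suppose that $k$ is a number field, that a finite group $\Gamma$ acts on $X$ over $k$, and that $\rho$ is a representation of $\Gamma$ over a number field $E$. Then*
$$\bigotimes_j\det\big((h^j(X)\otimes\rho)^\Gamma\big)^{(-1)^j}$$
*is isomorphic, as an absolute Hodge motive, to the motive of an algebraic Hecke character.*

**Corollary E.** *Let $X$ be a smooth projective complex surface with $b_1=0$. Suppose that the Hodge group of its transcendental cohomology $V$ is $\mathrm{SO}(V)$. Then every Hodge class on every power of $X$ is motivated.*

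By Zarhin's theorem [Za], the condition on $V$ holds whenever $p_g=1$ and $\mathrm{End}_{\mathrm{Hdg}}(V)=\mathbb Q$.

We do not prove that these classes are algebraic, although this now follows from the Lefschetz standard conjecture. We also do not treat determinants of arbitrary direct summands. In particular, $\det h^j(X)$ for even $j\ne n$ remains open in general when $n\ge3$.

### 1.4. Method

Our starting point is Terenzi's work on exceptional loci [T2]. There the stalks of a motivic local system are compared through its Tannakian group and its motive over the function field, and results descend from $\mathbb C$ by invariance of motivic Galois groups. We use the extreme case of this comparison. A motivic local system of rank one has no exceptional points, and all its stalks are the same motive.

A rigid variety lies in no useful family, so we construct one by convolution on $\mathbb G_m$. Its simple constituents are all constant, except for one skyscraper, which carries the determinant of cohomology. We identify this skyscraper by letting the motivic Galois group act on analytic germs of sheaves.

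The use of symmetric powers goes back to Deligne's 1974 letter to Serre [BE, Appendix]. Determinants on $\mathbb G_m$ were studied through the Mellin transform by Loeser and Sabbah [LS]. Our local models use logarithm sheaves, as in Beilinson's construction of nearby cycles [Be].

## 2. Motivic preliminaries

Varieties are quasi-projective over $\mathbb C$ unless stated otherwise. Fix a number field $E\subset\mathbb C$. Let $\mathcal M(X)$ be the category of perverse Nori motives on $X$ equipped with an action of $E$, and put $D(X)=D^b\mathcal M(X)$. Functors are derived. We write $\underline V$ for the constant object attached to a motive $V$, $\delta_x$ for the unit skyscraper at $x$, and $\mathbb L$ for the class of $E(-1)$ in the Grothendieck group.

A *motivic local system* is an object of $D(X)$ whose Betti realization is a local system in degree zero. This differs from the convention of [T2] by a shift.

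We use the following known results.

**(M1)** The categories $D(X)$ have the six operations, compatibly with Betti realization. Betti realization is exact and faithful on $\mathcal M(X)$, hence conservative on $D(X)$. Motivic local systems on a smooth connected variety form a Tannakian category. See [IM, Thm. 5.1], [T1, Thms. 2.1, 5.1, 6.3] and [Tu]. These statements extend formally from $\mathbb Q$ to $E$.

**(M2)** Over a subfield of $\mathbb C$, the semisimple Nori motives are André's motives ([Ar, Thm. 6.4.1], [HM, Ch. 10]). Motivated classes are absolute Hodge [An, §2.5]. Over $\mathbb C$, the motivic Galois group of a motive of abelian type equals its Mumford–Tate group, so Hodge realization is fully faithful on such motives [An, Thm. 0.6.2].

**(M3)** A motivic local system on a smooth curve has quasi-unipotent local monodromy. A motivic local system of rank one on a smooth connected variety has finite monodromy.

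To obtain (M3), descend to a countable field. By [T2, Props. 2.4 and 2.7], the generic germ is then a Nori motive over the function field. By (M2), its simple constituents are Tate twists of summands of the cohomology of smooth projective varieties. Spread these out and apply the local monodromy theorem and [D1, Cor. 4.2.8].

Fermat motives are generated by the motives of Fermat curves [SK], whose Jacobians have complex multiplication. They are therefore of abelian type, and they include the Tate motives.

Call a motive *mixed Fermat* if all its simple subquotients are Fermat. Mixed Fermat motives form a Tannakian subcategory closed under extensions. A mixed Fermat motive of rank one over $E$ is Fermat, because the socle of its underlying rational motive is $E$-stable. For motives of rank one, write $L\equiv L'$ if $L\otimes L'^{-1}$ is Fermat. This relation can be checked after enlarging $E$.

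**Lemma 2.1.** *Let $B$ be a smooth connected variety.*

1. *The monodromy invariants of a motivic local system $M$ on $B$ underlie a constant subobject of $M$.*
2. *If $M$ has rank one, all its stalks are isomorphic motives.*
3. *If $B$ is a curve, $P\in\mathcal M(B)$ is simple and $H^{-1}(B,P)\neq0$, then $P$ is lisse.*

*Proof.* (1) The adjunction map $\underline{H^0(B,M)}\to M$ realizes to the inclusion of the invariants.

(2) By (M3) and (1), $M$ becomes constant on a connected finite étale cover.

(3) The adjunction map $\underline{H^{-1}(B,P)}[1]\to P$ is nonzero, hence surjective. A quotient of a lisse perverse sheaf is lisse. ∎

## 3. Vanishing cycles and a motivic substitute

### 3.1. Topological facts

Let $f:Y\to\mathbb G_m$ be a morphism, and $\mathcal B$ a constructible complex on an analytic neighbourhood of $y\in Y$. Put
$$\Phi_y(\mathcal B)=\big(R\Gamma_{\{|f|\ge|f(y)|\}}\mathcal B\big)_y .$$
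This is the stalk of the vanishing cycle complex, in the perverse normalization [KS, §8.6]. When $\mathcal B$ is motivic, we apply $\Phi_y$ to its Betti realization. On $\mathbb G_m$ itself we take $f=\mathrm{id}$. The following facts are standard.

**(V1)** Vanishing cycles commute with proper direct image. They vanish where $Y$ is locally a product over $\mathbb G_m$ and $\mathcal B$ is pulled back from the fibre.

**(V2)** On $\mathbb G_m$, the functor $\Phi_s$ is t-exact for the perverse t-structure. A perverse sheaf is lisse near $s$ if and only if $\Phi_s$ vanishes on it. For the intermediate extension of a local system with local monodromy $\gamma_s$, one has $\dim\Phi_s=\operatorname{rk}(\gamma_s-1)$.

**(V3)** (Thom–Sebastiani [Ma].) Let $f$ be the product map on $\mathbb G_m^\mu$, and $w=(a_1,\dots,a_\mu)$. The inclusion $\prod_i\{|t_i|\ge|a_i|\}\subset\{|f|\ge|f(w)|\}$ induces an isomorphism
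$$\bigotimes_i\Phi_{a_i}(\mathcal F_i)\xrightarrow{\ \sim\ }\Phi_w(\mathcal F_1\boxtimes\dots\boxtimes\mathcal F_\mu).$$
This is the additive statement in the coordinates $\log(t_i/a_i)$. By construction, the map is natural in the germs $\mathcal F_i$ and compatible with permutations, with Koszul signs.

Write $A*B=m_!(A\boxtimes B)$, where $m$ is the multiplication of $\mathbb G_m$.

**Lemma 3.1.** *Let $A$ and $B$ be constructible complexes on $\mathbb G_m$ whose cohomology sheaves have unipotent monodromy at $0$. Then the same holds for $A*B$. The analogous statement holds at $\infty$.*

*Proof.* Choose $\epsilon>0$ such that $A$ and $B$ are lisse on $0<|t|<2\epsilon$. There they are iterated extensions of shifted constant sheaves. Over the circle $|s|=\epsilon^2$, split the space $\{xy=s\}$ into the closed part $|x|\ge\epsilon$ and the open part $|y|>\epsilon$.

On the closed part we have $|y|\le\epsilon$, so $B(y)$ is an iterated extension of shifted constant sheaves. The coordinates $(x,s)$ identify this part with $\{|x|\ge\epsilon\}\times S^1$, and $A(x)$ comes from the first factor. Its contribution to $A*B$ is therefore an iterated extension of constant complexes on $S^1$.

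The open part is treated in the same way, using $(y,s)$. For $\infty$, apply $t\mapsto1/t$. ∎

### 3.2. The functor $T$

Fix $c\in\mathbb G_m$. Let $j:\mathbb G_m\setminus\{c\}\to\mathbb G_m$ be the inclusion, and put $J=j_*E$. For $f:Y\to\mathbb G_m$, let $i$ be the inclusion of $f^{-1}(c)$ and $\kappa$ that of its complement. Define
$$T(\mathcal B)=i^!(\mathcal B\otimes f^*J),\qquad T_y(\mathcal B)=T(\mathcal B)_y\quad(y\in f^{-1}(c)).$$
These are triangulated functors on motivic complexes. The same formula defines $T_y$ on analytic germs of constructible complexes, compatibly with Betti realization.

**Lemma 3.2.**

1. *$T$ commutes with proper direct image and étale inverse image over $\mathbb G_m$.*
2. *There is a distinguished triangle $i^*\mathcal B(-1)[-2]\to i^!\mathcal B\to T(\mathcal B)\to$.*
3. *There is a natural map $i^*Q\otimes T(A)\to T(Q\otimes A)$, which is the identity for $Q=E$.*
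4. *If $\Phi_y(\mathcal B)=0$, then $T_y(\mathcal B)=0$. This also holds for analytic germs.*

*Proof.* Part (1) follows from the projection formula and base change. Part (2) follows from the triangle $\delta_c(-1)[-2]\to E\to J\to$.

For (3), put $A'=A\otimes f^*J$ and take the adjoint of
$$i_*(i^*Q\otimes i^!A')=Q\otimes i_*i^!A'\to Q\otimes A'.$$

By conservativity, it suffices to prove (4) topologically. The localization triangle identifies $T_y(\mathcal B)[1]$ with the cone of
$$\mathcal B_y\otimes J_c\to(\kappa_*\kappa^*\mathcal B)_y.$$
Let $\mathcal C$ be the direct image of $\mathcal B$ from a Milnor neighbourhood of $y$ to a small disc $\Delta$ around $c$. It is locally constant on $\Delta^*=\Delta\setminus\{c\}$, and the displayed map is
$$\mathcal C_c\otimes R\Gamma(\Delta^*,E)\to R\Gamma(\Delta^*,\mathcal C).$$
Since $\Phi_c(\mathcal C)=\Phi_y(\mathcal B)=0$, the complex $\mathcal C$ is constant. So this map is an isomorphism. ∎

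## 4. The formula on the projective line

**Proposition 4.1.** *Let $S\subset\mathbb G_m$ be finite and $U=\mathbb G_m\setminus S$. Let $M$ be a motivic local system on $\mathbb P^1\setminus S$, and let $x\in U$. Then*
$$\det R\Gamma_c(U,M)\equiv(\det M_x)^{-|S|}.$$

The proof occupies this section.

By (M3), we may enlarge $E$ so that it contains all $e$-th roots of unity, where $e$ is chosen so that these include all local monodromy eigenvalues of $M$. Both sides are multiplicative in exact sequences, so we may then assume that $M$ is simple.

If $M=\underline V$ is constant, then $[R\Gamma_c(U,M)]=(\mathbb L-1-|S|)[V]$ and the result follows. So assume that $M$ is not constant. By Lemma 2.1(1), neither $M$ nor its dual has invariants. Hence $S\ne\emptyset$, and $R\Gamma_c(U,M)$ is concentrated in degree one. Put
$$r=\operatorname{rk}M,\qquad \mu=r|S|=\operatorname{rk}H^1_c(U,M),\qquad c=\prod_{a\in S}a^r .$$

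### Step 1. A symmetric power with one critical point

Let $\mathcal F$ be the extension by zero of $M|_U$ to $\mathbb P^1$. Writing $t_i=[x_i:y_i]$, define
$$W=\Big\{(t_1,\dots,t_\mu,s)\in(\mathbb P^1)^\mu\times\mathbb G_m:\ \prod x_i=s\prod y_i\Big\}.$$
The projection $f:W\to\mathbb G_m$ is proper. The open set where all $t_i$ lie in $\mathbb G_m$ is $\mathbb G_m^\mu$, and there $f$ is the product map.

Let $\mathcal B$ be the pullback of $\mathcal F^{\boxtimes\mu}$ to $W$. Let $q:W\to Y=W/\mathfrak S_\mu$ be the quotient map, and write $f$ also for the induced map on $Y$. Define the motivic objects
$$\mathcal G=(q_*\mathcal B)^{\mathfrak S_\mu},\qquad C=f_*\mathcal G,$$
where invariants are the image of the averaging idempotent. By the Künneth formula and the sign rule,
$$R\Gamma_c(\mathbb G_m,C)\cong\big(\det H^1_c(U,M)\big)[-\mu].\tag{1}$$

For $a\in S$, the stalk $\mathcal F_a$ is zero. Thus $\Phi_a(\mathcal F)=V_a[-1]$, where $V_a$ is the $r$-dimensional space of sections of $M$ on the region $|t|<|a|$ near $a$.

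Choose $w=(a_1,\dots,a_\mu)\in S^\mu$ in which each element of $S$ occurs exactly $r$ times. Let $\Sigma\subset\mathfrak S_\mu$ be its stabilizer, and put $p=q(w)$. Then $f(p)=c$.

**Lemma 4.2.** *We have $\Phi_y(\mathcal G)=0$ for $y\ne p$. Moreover, naturally in the germs of $\mathcal F$ along $S$,*
$$\Phi_p(\mathcal G)=\Big(\bigotimes_{a\in S}\det V_a\Big)[-\mu].\tag{2}$$

*Proof.* For $w'\in W$, the complex $\Phi_{q(w')}(\mathcal G)$ is the part of $\Phi_{w'}(\mathcal B)$ invariant under the stabilizer of $w'$.

Suppose that some coordinate $t_i$ of $w'$ is not in $S$. Let $\mathbb G_m$ act on $W$ by multiplying $t_i$ and $s$ by the same scalar. This action trivializes $W$ over $\mathbb G_m$.

If $t_i\in U$, then $\mathcal F$ is constant near $t_i$. If $t_i\in\{0,\infty\}$, then $t_i$ is fixed by scaling, and near it $\mathcal F$ is the extension by zero of a constant sheaf on a punctured disc. In both cases $\mathcal B$ is pulled back from the fibre near $w'$. So $\Phi_{w'}(\mathcal B)=0$ by (V1).

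Now let $w'\in S^\mu$, with $a$ occurring $n_a$ times. By (V3), the invariant part of $\Phi_{w'}(\mathcal B)$ is $\big(\bigotimes_a\bigwedge^{n_a}V_a\big)[-\mu]$. Since $\sum n_a=r|S|$, this vanishes unless every $n_a$ equals $r$. ∎

### Step 2. The constituents of $C$

**Lemma 4.3.** *There are a motive $L$ of rank one and a virtual motive $z$ such that*
$$[C]=(-1)^\mu[L\otimes\delta_c]+\underline z\quad\text{in }K_0(\mathcal M(\mathbb G_m)).\tag{3}$$

*Proof.* By Lemma 4.2 and (V1), $\Phi_s(C)=0$ for $s\neq c$, and $\Phi_c(C)$ is one-dimensional and lies in degree $\mu$.

Consider the simple motivic constituents of the perverse cohomology objects of $C$, counted with multiplicity. By (V2), exactly one of them, say $P$, is not lisse. It occurs in degree $\mu$, is lisse away from $c$, and satisfies $\dim\Phi_c(P)=1$.

The object $C$ is a summand of the $\mu$-fold convolution of $\mathcal F|_{\mathbb G_m}$, and $M$ has trivial monodromy at $0$ and $\infty$. By Lemma 3.1, all constituents have unipotent monodromy at $0$ and $\infty$. Since $\pi_1(\mathbb G_m)=\mathbb Z$, each lisse constituent has nonzero invariants. It is therefore constant, by Lemma 2.1(1).

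It remains to show that $P$ is supported at $c$. Suppose not. Being simple, $P$ is then the intermediate extension of its restriction to $\mathbb G_m\setminus\{c\}$. Its realization is $(R^0j_*\mathcal V)[1]$ for a nonzero local system $\mathcal V$.

The monodromy group of $\mathcal V$ is generated by the two unipotent operators
$$\alpha=\gamma_0,\qquad\beta=\gamma_0\gamma_c=\gamma_\infty^{-1}.$$
By (V2), $\beta-\alpha$ has rank one. Write $\beta-\alpha=\ell(\cdot)\,v$.

We now use the usual reducibility argument for hypergeometric groups [BH]. Choose a nonzero vector $v'$ fixed by $\alpha$ and a nonzero linear form $\xi$ fixed by $\beta$. Then
$$0=\xi(\beta v')-\xi(\alpha v')=\ell(v')\,\xi(v).$$
If $\ell(v')=0$, both operators fix $v'$. If $\xi(v)=0$, both fix $\xi$. So $\mathcal V$ or its dual has a nonzero global section.

Lemma 2.1(3), applied to $P$ or to its Verdier dual, now shows that $P$ is lisse. This is a contradiction. Hence $P=L\otimes\delta_c$, and $L$ has rank $\dim\Phi_c(P)=1$. ∎

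Apply $R\Gamma_c$ to (3) and use (1). The constant term contributes $(\mathbb L-1)z$, whose determinant is a Tate motive. Therefore
$$\det H^1_c(U,M)\equiv L.\tag{4}$$

Next apply $T$ to (3). By Lemmas 3.2 and 4.2, $T(\mathcal G)$ is supported at $p$, so $T(C)=T_p(\mathcal G)$. The functor $T$ kills constant objects on $\mathbb G_m$. Lemma 3.2(2) then gives
$$[T_p(\mathcal G)]=(-1)^\mu\big([L]-[L(-1)]\big).$$
The simple motives $L$ and $L(-1)$ are not isomorphic. Consequently
$$L\text{ is a subquotient of }H^*T_p(\mathcal G)=\big(H^*T_w(\mathcal B)\big)^\Sigma .\tag{5}$$

### Step 3. Local models

We use two kinds of motivic local systems on $\mathbb G_m$.

- For $\zeta^e=1$, let $\mathcal K_\zeta$ be the rank one summand, with monodromy $\zeta$, of the direct image of $E$ under the $e$-th power map.
- The decomposition $R\Gamma(\mathbb G_m,E)=E\oplus E(-1)[-1]$ gives an extension $0\to E\to\mathcal E\to E(-1)\to0$ with nontrivial unipotent monodromy.

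The monodromy of $\mathcal K_\zeta\otimes\operatorname{Sym}^k\mathcal E$ is one Jordan block, of size $k+1$ and eigenvalue $\zeta$. The simple subquotients of its stalks are Tate motives.

For each $a\in S$, take a direct sum of such objects in the coordinate $t-a$. In this way we choose a motivic local system $N_a$ on $\mathbb A^1\setminus\{a\}$ whose monodromy at $a$ is conjugate to that of $M$. Let $A_a$ be its extension by zero to $\mathbb A^1$. Put
$$A=A_{a_1}\boxtimes\dots\boxtimes A_{a_\mu},$$
restricted to $\mathbb G_m^\mu$.

**Lemma 4.4.** *The motive $H^*T_w(A)$ is mixed Fermat.*

*Proof.* Let $\pi_a:\mathbb A^1\to\mathbb A^1$ be the map $z\mapsto a+z^e$. Then $A_a$ is an iterated extension of Tate twists of summands of $\ker(\pi_{a*}E\to\delta_a)$.

By dévissage and Lemma 3.2(1), it suffices to treat $T_0(E)$ near the origin of $\mathbb A^I$, for each $I\subset\{1,\dots,\mu\}$, with respect to the function
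$$f=\prod_{i\in I}(a_i+z_i^e)\prod_{i\notin I}a_i .$$
Telescoping gives $f-c=\sum_{i\in I}h_iz_i^e$, with polynomials $h_i$ satisfying $h_i(0)=c/a_i\ne0$. On an étale neighbourhood of the origin, the functions $h_i^{1/e}z_i$ are étale coordinates. By Lemma 3.2(1), we may therefore assume that $f=c+\sum z_i^e$.

Let $\Omega=\{\sum z_i^e\neq0\}\subset\mathbb A^I$, with inclusion $\kappa$. By Lemma 3.2(2) and localization, $T_0(E)$ is an iterated extension of shifts of Tate motives and of $(\kappa_*E)_0$.

The set $\Omega$ is stable under scaling. Hence the restriction map $R\Gamma(\Omega,E)\to(\kappa_*E)_0$ is an isomorphism in Betti realization, and so an isomorphism of motivic complexes.

Finally, $\Omega$ is either empty or a $\mathbb G_m$-bundle over the complement of a Fermat hypersurface in projective space. The two Gysin sequences show that its cohomology is mixed Fermat. ∎

### Step 4. Two motivic pairings

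The sheaves $A_a$ and $\mathcal F$ have isomorphic analytic germs at $a$. An individual isomorphism need not be motivic. However, the space of all homomorphisms between these germs is a motive.

Let $j_a:U\to U\cup\{a\}$ be the inclusion, and put
$$Q_a=j_{a*}(N_a^\vee\otimes M),\qquad \mathcal H_a=H^0\big((Q_a)_a\big).$$
The realization of $\mathcal H_a$ is the space of homomorphisms $N_a\to M$ on a small punctured disc around $a$. Equivalently, it is the space of homomorphisms of germs $A_a\to\mathcal F$ at $a$.

*The first pairing.* Evaluation gives maps $Q_a\otimes A_a\to\mathcal F$ on $U\cup\{a\}$. With $Q=\boxtimes_iQ_{a_i}$, we obtain $Q\otimes A\to\mathcal B$ on a Zariski neighbourhood of $w$. Lemma 3.2(3) then gives a morphism of motives
$$\Big(\bigotimes_{i=1}^\mu\mathcal H_{a_i}\Big)\otimes H^*T_w(A)\longrightarrow H^*T_w(\mathcal B).\tag{6}$$
Its realization is
$$\theta_1\otimes\dots\otimes\theta_\mu\otimes v\longmapsto T_w(\theta_1\boxtimes\dots\boxtimes\theta_\mu)(v).$$
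Indeed, the $\theta_i$ define a morphism $E\to Q$ on an analytic neighbourhood of $w$, and the map of Lemma 3.2(3) is natural in $Q$.

*The second pairing.* Put
$$R_a=H^0\Big(\big(j_{a*}(\det N_a^\vee\otimes\det M)\big)_a\Big).$$
The lax monoidal structure of $j_{a*}$ and antisymmetrization give a morphism of motives
$$\mathcal H_a^{\otimes r}\longrightarrow R_a,\qquad\theta^{\otimes r}\longmapsto\det\theta.\tag{7}$$

The rank one system $\det N_a^\vee\otimes\det M$ has trivial monodromy at $a$. Its intermediate extension to $U\cup\{a\}$ is therefore a motivic local system, with stalk $R_a$ at $a$. Lemma 2.1(2) gives
$$R_a\cong\det(N_{a,x})^{-1}\otimes\det M_x .\tag{8}$$
The first factor on the right is a Tate motive.

### Step 5. Identification of $L$

Let $\mathcal T$ be the Tannakian category over $E$ generated by $M_x$, $E(1)$ and the motives in (6) and (7). It contains $L$, by (5). Let $G$ be its Tannaka group for the Betti realization.

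The mixed Fermat objects of $\mathcal T$ are the representations of a quotient $G/G_1$. Thus an object of $\mathcal T$ is mixed Fermat exactly when $G_1(\mathbb C)$ acts trivially on it. From now on, realizations have complex coefficients.

Fix $g\in G_1(\mathbb C)$. For each $a\in S$, choose $\theta_a\in\mathcal H_a$ that is an isomorphism of germs, and define
$$u_a=(g\theta_a)\circ\theta_a^{-1}.$$
This is an endomorphism of the analytic germ of $\mathcal F$ at $a$. Equivariance of (7) gives
$$g(\det\theta_a)=\det(g\theta_a)=\det(u_a\mid V_a)\cdot\det\theta_a.$$
By (8), it follows that
$$\det(u_a\mid V_a)=\det(g\mid M_x).\tag{9}$$

Put $\theta=\boxtimes_i\theta_{a_i}$ and $u=\boxtimes_iu_{a_i}$. By Lemma 4.4, $g$ acts trivially on $H^*T_w(A)$. Equivariance of (6) therefore gives
$$g\big(T_w(\theta)v\big)=T_w\big(\boxtimes_i\,g\theta_{a_i}\big)v=T_w(u)\,T_w(\theta)v .$$
Since $T_w(\theta)$ is an isomorphism, $g$ acts on $H^*T_w(\mathcal B)$ as $T_w(u)$.

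The endomorphism $u$ commutes with $\Sigma$. So it induces an endomorphism, also written $u$, of the germ of $\mathcal G$ at $p$. The element $g$ acts on $H^*T_p(\mathcal G)$ as $T_p(u)$. By (2) and (9), $u$ acts on $\Phi_p(\mathcal G)$ by the scalar
$$\lambda=\det(g\mid M_x)^{|S|}.$$

The germ of a constructible sheaf has a finite-dimensional endomorphism algebra. Hence the germ of $\mathcal G$ splits as $\mathcal G'\oplus\mathcal G''$, with $u-\lambda$ nilpotent on $\mathcal G'$ and invertible on $\mathcal G''$.

On $\Phi_p(\mathcal G'')$, the map $u-\lambda$ is both zero and invertible. So $\Phi_p(\mathcal G'')=0$, and then $T_p(\mathcal G'')=0$ by Lemma 3.2(4). Thus $\lambda$ is the only eigenvalue of $g$ on $H^*T_p(\mathcal G)$.

By (5), $g$ acts on $L$ by $\lambda$. This holds for every $g\in G_1(\mathbb C)$, so $L\equiv(\det M_x)^{|S|}$. Together with (4), this gives
$$\det R\Gamma_c(U,M)=\big(\det H^1_c(U,M)\big)^{-1}\equiv(\det M_x)^{-|S|}.$$
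Proposition 4.1 is proved. ∎

## 5. Proof of Theorem A

Let $\Pi$ be the group of rank one motives modulo $\equiv$, written additively. For $K\in D(X)$, put
$$d_K(x)=[\det K_x]\in\Pi.$$
On a smooth connected subvariety where $K$ is lisse, the perverse cohomology objects of its restriction are shifted motivic local systems. By Lemma 2.1(2), $d_K$ is constant there. So $d_K$ is a constructible function, and Theorem A says that
$$[\det R\Gamma_c(X,K)]=\int_X d_K\,d\chi,\tag{10}$$
where the integral is taken with respect to the Euler characteristic.

Both sides of (10) are additive in distinguished triangles and in decompositions of $X$ into an open set and its complement. The formula is a tautology when $X$ is a point.

*The case $X=\mathbb A^1$.* By additivity, it suffices to treat a motivic local system on a dense open subset of $\mathbb P^1$. Choose a coordinate in which $0$ and $\infty$ belong to this subset, and remove these two points. Then (10) is Proposition 4.1, since $\chi(U)=-|S|$.

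*The case $X=\mathbb A^n$.* Let $\pi:\mathbb A^n\to\mathbb A^{n-1}$ be a coordinate projection. Base change and the case $n=1$ give
$$d_{\pi_!K}(y)=\int_{\pi^{-1}(y)}d_K\,d\chi.$$
Now apply induction on $n$ to $\pi_!K$, and use Fubini's theorem for Euler integration.

*The general case.* An affine variety is a closed subvariety of some $\mathbb A^n$, and we extend $K$ by zero. Any variety has a finite partition into affine ones. ∎

## 6. Applications

**Proposition 6.1.** *Let a finite group $\Gamma$ act on a quasi-projective complex variety $X$, and let $\rho$ be a representation of $\Gamma$ over $E$. Then*
$$\bigotimes_j\det\big((H^j_c(X)\otimes\rho)^\Gamma\big)^{(-1)^j}$$
*is a Fermat motive.*

*Proof.* Let $\pi:X\to X/\Gamma$ be the quotient map, and put $K=(\pi_*E\otimes\rho)^\Gamma$. The displayed motive is $\det R\Gamma_c(X/\Gamma,K)$. Since $\pi$ is finite, every stalk of $K$ is a sum of copies of the unit motive. Apply Theorem A. ∎

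**Proof of Theorem B.** Apply Proposition 6.1 with $\Gamma=1$ and $E=\mathbb Q$. For $j<n$, Poincaré duality shows that $\det h^j(X)\otimes\det h^{2n-j}(X)$ is a Tate motive. These two factors occur with the same sign in the alternating product.

Hence $\det h^n(X)$ is Fermat, and so of abelian type. Its Hodge realization is $\mathbb Q(-nb/2)$. By (M2), it is isomorphic to this Tate motive. ∎

**Proof of Theorem C.** Apply Proposition 6.1 to $\Gamma=\langle\tau\rangle$ and the appropriate faithful character. It shows that $\bigotimes_j\det_E h^j(X,\tau)^{(-1)^j}$ is Fermat.

Hard Lefschetz for a $\tau$-invariant ample class gives $E$-linear isomorphisms
$$h^{2n-j}(X,\tau)\cong h^j(X,\tau)(j-n)\qquad(j<n).$$
So every factor with $j\ne n$ is of abelian type, and therefore the factor with $j=n$ is too. The assertion about Hodge classes follows from (M2). ∎

**Proof of Theorem D.** Write $G_K$ for the motivic Galois group of a field $K\subset\mathbb C$. Terenzi's invariance theorem [T2, Prop. 2.11] says that $G_{\mathbb C}\to G_{\bar k}$ is surjective. Moreover, the sequence
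$$1\to G_{\bar k}\to G_k\to\operatorname{Gal}(\bar k/k)\to1$$
is exact [HM, Thm. 9.1.16]. So the image of $G_{\mathbb C}$ in $G_k$ is exactly the subgroup acting trivially on Artin motives. Part (1) now follows from Theorem B.

For (2), let $D$ be the motive in the statement. By Proposition 6.1, the rational motive underlying $D_{\mathbb C}$ lies in the Tannakian category generated by $F_{\mathbb C}$, where $F$ is a finite sum of motives of Fermat curves over $k$.

By the first paragraph, the subgroup of $G_k$ acting trivially on $F$ and on all Artin motives acts trivially on $D$. Thus $D$ lies in the category generated by Artin motives and by abelian varieties over $k$ with potential complex multiplication.

Pass to absolute Hodge motives. In this category of CM motives, the objects of rank one with coefficients in $E$ are the motives of algebraic Hecke characters [Sc, Ch. I, §§4–6]. ∎

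**Proof of Corollary E.** The motive of $X$ is the sum of its transcendental part $V$ and of Tate motives. By Theorem B, $\det(V(1))$ is the unit motive.

Let $G$ be the motivic Galois group of $V\oplus\mathbb Q(1)$. The kernel of its action on $\mathbb Q(1)$ preserves the intersection form and the determinant class, so it lies in $\mathrm{SO}(V)$. The Mumford–Tate group is a subgroup of $G$ that contains $\mathrm{SO}(V)$ and surjects onto $\mathrm{GL}(\mathbb Q(1))$. The two groups are therefore equal. So they have the same invariants in every $H^{2p}(X^m,\mathbb Q(p))$. ∎
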